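\documentclass[11pt]{amsart}
\usepackage{times,amssymb}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
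\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remarks}{Remarks}

\begin{document}

\title[Support varieties and Sylow theory]{Support varieties and Sylow theory for finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $\cG$ be a finite group scheme over a perfect field $k$ of characteristic $p>0$ that is not linearly reductive. We prove that its projective support variety $\Proj \HH^\bullet(\cG,k)$ is geometrically rationally chain connected, simply connected and acyclic modulo $p$. For $k=\FF_q$, its number of rational points is congruent to $1$ modulo $q$. As a consequence, the congruences of Frobenius and Sylow hold for restricted Lie algebras and infinitesimal group schemes over finite fields. The proofs work for every $p$ and use no classification results. \end{abstract}

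\maketitle

\section*{Introduction}
Let $k$ be a perfect field of characteristic $p>0$ and $\cG$ be a finite group scheme over $k$. We write $\HH^\bullet(\cG,k)$ for the even cohomology ring if $p$ is odd, and for the full cohomology ring if $p=2$. This algebra is finitely generated \cite{FS97}, so that
\[ X(\cG) := (\Proj \HH^\bullet(\cG,k))_{\rm red}\]
is a projective variety. It is empty exactly when $\cG$ is linearly reductive. If $\cG$ has height one, with restricted Lie algebra $(\fg,[p])$, then $X(\cG)$ is homeomorphic to the projectivization of the nullcone $V(\fg):=\{x \in \fg \ ; \ x^{[p]}=0\}$.

The geometric methods of modular representation theory take place on $X(\cG)$. Its closed subsets are the supports of modules \cite{FP05}, it carries the vector bundles associated with modules of constant Jordan type over infinitesimal groups \cite{FP11}, and its line bundles give rise to endotrivial modules \cite{Ba10}. Global properties of such varieties have strong algebraic consequences. For instance, Chang and Farnsteiner \cite{CF22}, building on Benson and Carlson \cite{BC20}, determined the endotrivial modules of supersolvable restricted Lie algebras in odd characteristic by proving that the variety of two-dimensional elementary abelian subalgebras of a unipotent Lie algebra is connected.

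This leads to the question of what can be said about the global geometry of $X(\cG)$ for an arbitrary $\cG$. For finite groups one has Quillen's stratification \cite{Qu71}. In general, to our knowledge, the only available result of this kind is that $X(\cG)$ is connected, which goes back to Carlson \cite{Ca84} and Friedlander--Parshall \cite{FP86}. Our first main result shows that much more is true:

\bigskip

\begin{thmA} Suppose that $k$ is algebraically closed and that $\cG$ is not linearly reductive. Then the following statements hold:
\begin{enumerate}
\item Any two points of $X(\cG)$ are joined by a chain of rational curves.
\item $X(\cG)$ is simply connected.
\item $\HH^i_{\text{\rm \'et}}(X(\cG),\ZZ/p)=(0)$ for all $i>0$.
\end{enumerate} \end{thmA}

\bigskip
\noindent
By the Artin--Schreier sequence, (3) says that Frobenius acts nilpotently on $\HH^i(X(\cG),\cO)$ for $i>0$. Thus support varieties share basic features with Fano varieties, although they are usually reducible and singular. Theorem A is the analogue for group schemes of Webb's conjecture \cite{We87}, proved by Symonds \cite{Sy98}, that the orbit space of the $p$-subgroup complex of a finite group is contractible. We use Symonds' theorem when the identity component of $\cG$ is multiplicative, and only then.

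There is an arithmetic counterpart. Throughout, $\ell\ne p$ is a prime.

\bigskip

\begin{thmB} Suppose that $k=\FF_q$ and that $\cG$ is not linearly reductive. Then every eigenvalue of Frobenius on $\HH^i_{\text{\rm \'et}}(X(\cG)_{\bar k},\QQ_\ell)$, $i>0$, is $q$ times an algebraic integer. In particular,
\[ |X(\cG)(\FF_q)| \equiv 1 \pmod q.\] \end{thmB}

\bigskip
\noindent
For a finite group of order divisible by $p$, Frobenius' theorem implies that the number of solutions of $g^{p^m}=1$ is divisible by $p$, and Sylow's theorem says that the number of maximal $p$-subgroups is $1$ modulo $p$. The proofs count orbits. An infinitesimal group has only one rational point, and its maximal unipotent subgroups need not even have the same order. The congruences nevertheless survive:

\bigskip

\begin{thmC} Let $\cG$ be an infinitesimal group scheme over $\FF_q$ that is not multiplicative.
\begin{enumerate}
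\item For every $r\ge 1$, the number of homomorphisms $\GG_{a(r)}\lra\cG$ is divisible by $q$.
\item The number of maximal unipotent subgroup schemes of $\cG$ that contain a given unipotent subgroup scheme is congruent to $1$ modulo $q$.
\end{enumerate}
If $(\fg,[p])$ is a restricted Lie algebra over $\FF_q$ that is not a torus, then the number of solutions of $x^{[p]^m}=0$ is divisible by $q$ for every $m\ge1$, and the number of maximal unipotent $p$-subalgebras is congruent to $1$ modulo $q$. \end{thmC}

\bigskip
\noindent
The main step is a comparison of $X(\cG)$, for infinitesimal $\cG$, with the hypersurface of non-regular elements in $\PP(\Lie(\cG))$, which has small degree. The two varieties are linked by the relation of commuting. The fibres of this correspondence are cones on one side and support varieties of centralizers on the other, which allows an induction.

The argument is modelled on the comparison, due to Brown \cite{Br75} and Quillen \cite{Qu78}, of the singular set of a finite group action with the $p$-subgroup complex. The idea of finding non-regular elements by means of the $C_1$-property is classical, and the mere existence of a nonzero rational point of $V(\fg)$ over a finite field should be credited to Premet \cite{Pr87}. We do not address the classification of endotrivial modules here, but Corollary \ref{Pic} records a consequence for the line bundles attached to them.

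Section \ref{S:PL} isolates a class of varieties that is stable under suitable correspondences. Section \ref{S:Inf} treats infinitesimal groups, and Section \ref{S:Fin} completes the proofs of Theorems A and B. The final section contains the proof of Theorem C and examples showing the limits of our results. We refer to \cite{DG} and \cite{SF} for group schemes and restricted Lie algebras. Lie algebras and modules are finite dimensional, and cohomology of varieties is \'etale cohomology.

\bigskip

\section{Point-like varieties} \label{S:PL}
Varieties are reduced, but may be reducible. Closed subsets and fibres are given their reduced structure. Let $Y$ be a non-empty projective variety over an algebraically closed field. We call $Y$
\begin{itemize}
\item \textit{rationally chain connected}, if any two of its points lie on a connected union of finitely many images of $\PP^1$;
\item \textit{simply connected}, if it is connected and each of its finite \'etale covers has a section;
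\item \textit{acyclic}, if it is connected and $\HH^i(Y,\ZZ/p)=(0)$ for $i>0$.
\end{itemize}
Covers are understood to be non-empty. An algebraic number is \textit{divisible by $q$} if it is $q$ times an algebraic integer.

\begin{Definition} A projective $k$-variety $Y$ is \textit{point-like}, provided
\begin{enumerate}
\item[(P1)] $Y(F)\ne\emptyset$ for every perfect $C_1$-field $F\supseteq k$,
\item[(P2)] $Y_K$ is rationally chain connected, simply connected and acyclic for every algebraically closed field $K\supseteq k$, and
\item[(P3)] if $k=\FF_q$, then the eigenvalues of geometric Frobenius on $\HH^i(Y_{\bar k},\QQ_\ell)$ are divisible by $q$ for all $i>0$.
\end{enumerate} \end{Definition}

\noindent
Condition (P3) may be checked after a finite extension of $k$. By the trace formula, a point-like variety over $\FF_q$ satisfies $|Y(\FF_q)|\equiv 1 \pmod q$. We shall use two standard facts.
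\begin{enumerate}
\item[(F1)] If $f:Y\lra Z$ is a proper morphism of varieties whose geometric fibres are simply connected, then $f^\ast$ is an equivalence between the categories of finite \'etale covers. This follows from proper base change for sheaves of sets and of groups \cite[XII.5.1]{SGA4}.
\item[(F2)] Let $\mathcal F$ be a constructible $\QQ_\ell$-sheaf on a variety $Z$ over $\FF_q$. If the Frobenius eigenvalues on the stalk at each closed point $z$ are divisible by $|\kappa(z)|$, then those on $\HH^\ast_c(Z_{\bar k},\mathcal F)$ are divisible by $q$. This is Deligne's integrality theorem \cite[(5.2.2)]{De73}, applied to $\mathcal F(1)$.
\end{enumerate}

\bigskip

\begin{Lemma} \label{Glue} Let $f:Y\lra Z$ be a surjective morphism of projective varieties over an algebraically closed field, $T\lra Z$ be a finite \'etale cover. If there is a $Z$-morphism $s:Y\lra T$ that is constant on the fibres of $f$, then $T\lra Z$ has a section. \end{Lemma}

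\begin{proof} The subset $s(Y)\subseteq T$ is closed, and $s(Y)\lra Z$ is finite, unramified and bijective on closed points. Hence it is a surjective closed immersion. As $Z$ is reduced, it is an isomorphism. \end{proof}

\bigskip

\begin{Proposition} \label{Fib} Let $f:Y\lra Z$ be a morphism of projective $k$-varieties. Suppose that, for every perfect field $F\supseteq k$ and every $z\in Z(F)$, the fibre $Y_z$ is a point-like $F$-variety. Then $Y$ is point-like if and only if $Z$ is point-like. \end{Proposition}

\begin{proof} The equivalence of (P1) for $Y$ and for $Z$ is clear. Let $K\supseteq k$ be algebraically closed. For simple connectedness we use (F1). Proper base change gives $Rf_\ast\ZZ/p=\ZZ/p$, which settles acyclicity.

As $f$ is surjective, $Z_K$ is rationally chain connected if $Y_K$ is. For the converse, let $\gamma:\PP^1_K\lra Z_K$ be a morphism. The perfect closure $F$ of $K(t)$ is a $C_1$-field by Tsen's theorem. Hence the fibre over $\gamma\in Z(F)$ has an $F$-point, which is defined over some $K(t^{1/p^a})$. It extends to a morphism $\PP^1_K\lra Y_K$ whose image maps onto that of $\gamma$. We can thus lift each member of a chain of rational curves in $Z_K$, and join the lifts inside the fibres.

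Finally, let $k=\FF_q$, and let $\mathcal C$ be the cone of $\QQ_\ell\lra Rf_\ast\QQ_\ell$. The stalks of its cohomology sheaves are the reduced cohomology groups of the fibres. By (F2), the Frobenius eigenvalues on $\HH^\ast(Z_{\bar k},\mathcal C)$ are divisible by $q$. The long exact sequence shows that (P3) holds for $Y$ if and only if it holds for $Z$. \end{proof}

\bigskip
\noindent
In particular, being point-like is invariant under universal homeomorphisms.

A \textit{conical variety} is the spectrum $W$ of a reduced, finitely generated graded algebra $A=\bigoplus_{i\ge0}A_i$ with $A_0=k$. We put $\PP(W):=\Proj A$. If $F\supseteq k$ is perfect, then the fibre of $W\smallsetminus\{0\}\lra\PP(W)$ over an $F$-point is a torsor under the quotient of $\GG_m$ by a finite subgroup. By Hilbert's Theorem 90, the fibre is isomorphic to $\GG_m$, so that every $F$-point of $\PP(W)$ lifts to $W(F)$. A \textit{cone} is a variety $\PP(W\times\AAA^1)$, where the coordinate of $\AAA^1$ has some positive degree.

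\bigskip

\begin{Lemma} \label{Ex} The following varieties are point-like:
\begin{enumerate}
\item hypersurfaces $B\subseteq\PP^N$ defined by a nonzero form of degree $d$ with $1\le d\le N$; in particular, projective spaces;
\item cones.
\end{enumerate} \end{Lemma}

\begin{proof} (1) Property (P1) is the definition of a $C_1$-field. For (P2), we work over $K$. If $N\le2$, then $B$ is a point, a line, a pair of lines or a smooth conic, and (P2) is clear. Let $N\ge3$. Then $B$ is simply connected by the Lefschetz theorem \cite[XII.3.5]{SGA2}. As $d\le N$, the scheme defined by the form has $\HH^0(\cO)=K$ and $\HH^i(\cO)=(0)$ for $i>0$. The Artin--Schreier sequence shows that $B$ is acyclic.

This scheme is also the special fibre of a flat family of hypersurfaces over $K[[s]]$ with smooth generic fibre. Any two points of $B$ lift to sections after a finite base change. The geometric generic fibre is a smooth Fano variety, hence rationally chain connected \cite[V.2.13]{Ko96}. A chain of rational curves joining the two sections specializes to such a chain in $B$.

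For (P3), we use the theorem of Esnault and Katz \cite{EK05}: the Frobenius eigenvalues on $\HH^\ast_c((\PP^N\smallsetminus B)_{\bar k},\QQ_\ell)$ are divisible by $q^{\lfloor N/d\rfloor}$. The long exact sequence of the pair $(\PP^N,B)$ gives the assertion.

(2) Let $C=\PP(W\times\AAA^1)$, and let $o=[0,1]\in C(k)$ be the vertex. Then (P1) holds. Consider the projection
\[ \rho: C\smallsetminus\{o\}\lra\PP(W).\]
Its geometric fibre over $[w]$ is the quotient of $\{w\}\times\AAA^1$ by the finite stabilizer of $w$ in $\GG_m$. Up to a universal homeomorphism this is an affine line, and its closure is obtained by adding $o$. Hence $C_K$ is rationally chain connected.

The reduced cohomology of $C$ is the compactly supported cohomology of $C\smallsetminus\{o\}$. We have $\HH^\ast_c(\AAA^1,\ZZ/p)=(0)$, while $\HH^\ast_c(\AAA^1,\QQ_\ell)$ is $\QQ_\ell(-1)$ in degree $2$. The Leray spectral sequence of $\rho$, together with (F2), yields acyclicity and (P3).

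It remains to show that $C_K$ is simply connected. We work over $K$ and may assume $W\ne\{0\}$. Let $\tilde C\subseteq C\times\PP(W)$ be the closed subset formed by the graph of $\rho$ and $D:=\{o\}\times\PP(W)$. The geometric fibres of $\tilde C\lra\PP(W)$ are universally homeomorphic to $\PP^1$, and $D$ is a section. By (F1), restriction from $\tilde C$ to $D$ is an equivalence on finite \'etale covers. Let $T\lra C$ be a cover, $\tau\in T$ be a point above $o$. The constant map $D\lra\{\tau\}$ therefore extends to a $C$-morphism $\tilde C\lra T$. This morphism is constant on the fibres of $\tilde C\lra C$, and Lemma \ref{Glue} applies. \end{proof}

\bigskip

\section{Infinitesimal group schemes} \label{S:Inf}
Let $\cG$ be infinitesimal of height $\le r$, with Lie algebra $\fg$. We denote by $V_r(\cG)$ the variety of homomorphisms $\GG_{a(r)}\lra\cG$. It is conical via the action of $\GG_m$ on $\GG_{a(r)}$. By work of Suslin, Friedlander and Bendel \cite[(5.2)]{SFB97}, there is a natural homogeneous universal homeomorphism
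\[ V_r(\cG)\lra V(\cG):=(\Spec\HH^\bullet(\cG,k))_{\rm red}.\]
We may thus replace $X(\cG)$ by $\PP(V_r(\cG))$ whenever this is convenient.

Over an algebraically closed field, a restricted Lie algebra with nullcone $\{0\}$ is a torus, and in particular abelian; see \cite{Ch65} or \cite[(2.3.10)]{SF}. Hence the following conditions are equivalent: $X(\cG)=\emptyset$; $\fg$ is a torus; $\cG$ is multiplicative.

Let $n:=\dim_k\fg\ge1$, and write the characteristic polynomial of the generic element $y$ of $\fg$ as
\[ \det(T-\ad y)=\sum_{i=e}^n\delta_i(y)T^i \ \ ; \ \ \delta_e\ne0.\]
Each $\delta_i$ is a form of degree $n-i$, and $[y,y]=0$ implies $e\ge1$. We put $\delta:=\delta_e$ if $e<n$, and $\delta:=0$ if $e=n$. Let
\[ B(\fg):=\{[y]\in\PP(\fg) \ ; \ \delta(y)=0\}.\]
This is either $\PP^{n-1}$ or a hypersurface of degree $\le n-1$ in $\PP^{n-1}$. By Lemma \ref{Ex}(1), $B(\fg)$ is point-like.

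The following lemma is also a consequence of \cite{Pr87}. We give a direct proof.

\bigskip

\begin{Lemma} \label{Tor} Suppose that $k$ is algebraically closed and that $\fg$ is not a torus. If $\delta(y)=0$, then the centralizer $C_\fg(y)$ is not a torus. \end{Lemma}

\begin{proof} Assume that $C_\fg(y)$ is a torus, of dimension $m$ say. Then $m<n$. Since $y\in C_\fg(y)$ is semisimple, $\ad y$ is diagonalizable, whence $\delta_m(y)\ne0$ and $e\le m$. It suffices to show that $e\ge m$, for then $\delta=\delta_m$.

Choose $w\in\fg$ with $\delta_e(w)\ne0$. We put $R:=k[[s]]$ and $y':=y+sw\in\fg_R$, so that $\delta_e(y')\ne0$. Let $D:=\ad y'$. By Hensel's Lemma, there is a $D$-stable decomposition
\[ \fg_R=\fh\oplus\fm,\]
where $D$ is topologically nilpotent on $\fh$ and invertible on $\fm$. We have $y'\in\fh$ and $\fh/s\fh=C_\fg(y)$.

The summand $\fh$ consists of those $a$ for which $D^{p^j}(a)$ tends to $0$. As all $D^{p^j}$ are derivations, $\fh$ is a subalgebra. For $a\in\fh$ we have $D(a^{[p]})=-(\ad a)^p(y')\in\fh$, so that the $\fm$-component of $a^{[p]}$ vanishes. Thus $\fh$ is a $p$-subalgebra.

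The equation $x^{[p]}=0$ defines a closed subscheme of the projective $R$-scheme $\PP(\fh)$. Its special fibre is empty, hence so is its generic fibre. Over an algebraic closure of $k((s))$, the algebra $\fh$ therefore becomes a torus. In particular, it is abelian, so that $\ker D$ has rank $\ge m$. Consequently, $\delta_i(y')=0$ for $i<m$, whence $e\ge m$. \end{proof}

\bigskip

\begin{Theorem} \label{Inf} If $\cG$ is infinitesimal and not multiplicative, then $X(\cG)$ is point-like. \end{Theorem}

\begin{proof} We use induction on the order of $\cG$, simultaneously for all perfect ground fields. The space $\fg^\cG$ of fixed points of the adjoint representation is a central $p$-subalgebra of $\fg$. Each of its $p$-subalgebras is the Lie algebra of a central subgroup of $\cG$ of height $\le1$. We distinguish three cases.

\medskip
(a) \textit{There is $z\in\fg^\cG\smallsetminus\{0\}$ with $z^{[p]}=0$.}

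\smallskip
\noindent
Then $z$ defines a central embedding $\GG_{a(1)}\hookrightarrow\cG$. For $s\in\AAA^1$, let $\psi_s$ be its composite with the homomorphism $\GG_{a(r)}\lra\GG_{a(1)} \ ; \ t\mapsto st^{p^{r-1}}$. The pointwise product $(\varphi,s)\mapsto\varphi\psi_s$ is an action of the additive group on $V_r(\cG)$. It is homogeneous if $s$ is given degree $p^{r-1}$.

Let $(v_i)$ be the basis of the group algebra $k\GG_{a(r)}$ that is dual to $(t^i)$, and put $u:=v_{p^{r-1}}$. The coproduct of $v_j$ is $\sum_iv_i\otimes v_{j-i}$. The map $(\psi_s)_\ast$ annihilates $v_i$ for $0<i<p^{r-1}$ and sends $u$ to $sz$. Hence
\[ (\varphi\psi_s)_\ast(u)=\varphi_\ast(u)+sz\in k\cG.\]
Choose a linear form $\lambda$ on $k\cG$ with $\lambda(z)=1$. The function $f(\varphi):=\lambda(\varphi_\ast(u))$ is homogeneous of degree $p^{r-1}$ and satisfies $f(\varphi\psi_s)=f(\varphi)+s$. The action thus gives an isomorphism $f^{-1}(0)\times\AAA^1\cong V_r(\cG)$ of conical varieties, and Lemma \ref{Ex}(2) applies.

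\medskip
(b) \textit{We have $\fg^\cG\ne(0)$, but (a) does not hold.}

\smallskip
\noindent
The $p$-map of $\fg^\cG$ is semilinear and injective. As $k$ is perfect, $\fg^\cG$ is a torus. The associated central subgroup $\cZ$ is linearly reductive, so that $\HH^\bullet(\cG/\cZ,k)\cong\HH^\bullet(\cG,k)$. Hence $X(\cG)\cong X(\cG/\cZ)$, and the inductive hypothesis applies.

\medskip
(c) \textit{We have $\fg^\cG=(0)$.}

\smallskip
\noindent
Consider the closed subset
\[ I:=\{([\varphi],[y])\in\PP(V_r(\cG))\times B(\fg) \ ; \ \text{the image of $\varphi$ fixes $y$}\}.\]
We show that both projections satisfy the hypothesis of Proposition \ref{Fib}. Let $F\supseteq k$ be perfect.

Let $[y]\in B(\fg)(F)$, and let $\cG_y\subseteq\cG_F$ be the stabilizer of the vector $y\in\fg_F$. The fibre of $I$ over $[y]$ is $\PP(V_r(\cG_y))$. Since $\fg^\cG=(0)$, the subgroup $\cG_y$ is proper. Its Lie algebra is $C_{\fg_F}(y)$, which is not a torus by Lemma \ref{Tor}. By the inductive hypothesis, the fibre is point-like.

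Now consider an $F$-point of $\PP(V_r(\cG))$, represented by a non-trivial homomorphism $\varphi$ defined over $F$. Let $W\subseteq\fg_F$ be the subspace fixed by the image of $\varphi$. The fibre of $I$ over $[\varphi]$ is
\[ \PP(\{y\in W \ ; \ \delta(y)=0\}).\]
The image of $\varphi$ is isomorphic to $\GG_{a(j)}$ for some $j\ge1$. Its Lie algebra is therefore a line $Fx$ with $x^{[p]}=0$. As the image is commutative, we have $x\in W$, and $[x,W]=(0)$ by definition of $W$. Adding a commuting nilpotent endomorphism does not change the characteristic polynomial, so that
\[ \delta(y+cx)=\delta(y)\]
holds identically in $y\in W$ and $c$. Hence the fibre is a cone with vertex $[x]$, and it is point-like by Lemma \ref{Ex}(2).

Since $B(\fg)$ is point-like, Proposition \ref{Fib} shows first that $I$ is point-like, and then that $\PP(V_r(\cG))$ is. \end{proof}

\bigskip

\begin{Corollary} \label{Fix} Suppose that $k$ is algebraically closed and that $\cG$ is infinitesimal and not multiplicative. Every automorphism $\theta$ of $\cG$ of finite order $m$ prime to $p$ fixes a point of $X(\cG)$. \end{Corollary}

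\begin{proof} Let $F$ be the perfect closure of $k(t)$ and $L:=F(u)$, where $u^m=t$. Let $\gamma$ be a generator of the Galois group of $L\!:\!F$. Twisting by $\theta$ gives an $F$-form $\cG'$ of $\cG_F$ such that
\[ X(\cG')(F)=\{\xi\in X(\cG)(L) \ ; \ \gamma(\xi)=\theta(\xi)\}.\]
By Theorem \ref{Inf} and (P1), this set contains an element $\xi$. It extends to a morphism $\PP^1\lra X(\cG)$, where $\PP^1$ has coordinate $u^{1/p^a}$ for some $a$. Since $\gamma$ fixes the origin, $\theta$ fixes $\xi(0)$. \end{proof}

\bigskip

\section{Arbitrary finite group schemes} \label{S:Fin}
We begin with a version of Smith theory.

\bigskip

\begin{Lemma} \label{Smith} Let $N$ be a finite group acting on an acyclic projective variety $Y$ over an algebraically closed field of characteristic $p$. Then the following statements hold:
\begin{enumerate}
\item If $N$ is a $p$-group, then $Y^N$ is acyclic, and in particular non-empty.
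\item $Y/N$ is acyclic.
\item If $Y$ is simply connected and every element of $N$ of order prime to $p$ has a fixed point, then $Y/N$ is simply connected.
\end{enumerate} \end{Lemma}

\begin{proof} (1),(2) All coefficients are $\ZZ/p$. First let $|N|=p$, and put $U:=Y\smallsetminus Y^N$. As $U\lra U/N$ is an \'etale $N$-torsor, the complex
\[ R\Gamma(N,R\Gamma_c(U))\cong R\Gamma_c(U/N)\]
is bounded. Hence $\HH^i(N,R\Gamma(Y))\cong\HH^i(N,R\Gamma(Y^N))$ for large $i$. The left-hand side is one-dimensional. Since $N$ acts trivially on $Y^N$, the right-hand side is $\bigoplus_j\HH^j(Y^N)$. Thus $Y^N$ is acyclic. It follows that $R\Gamma_c(U)=0$, whence $R\Gamma_c(U/N)=0$. Consequently, $Y/N$ has the same cohomology as the image of $Y^N$, which is universally homeomorphic to $Y^N$.

Induction along a central series proves (1) and (2) for $p$-groups. In general, let $P\subseteq N$ be a Sylow $p$-subgroup and $h:Y/P\lra Y/N$ be the canonical map. Averaging over $N/P$ shows that $\ZZ/p$ is a direct summand of $h_\ast\ZZ/p$. This proves (2).

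(3) Let $T\lra Y/N$ be a finite \'etale cover. By assumption, there is a morphism $s:Y\lra T$ over $Y/N$. If $g\in N$ has a fixed point, then $s$ and $s\circ g$ agree there, and hence on the connected variety $Y$. By (1) and our hypothesis, the elements with fixed points generate $N$. Thus $s$ is $N$-invariant, and Lemma \ref{Glue} applies. \end{proof}

\bigskip
\noindent
Suppose that $\cG=\cH\rtimes\pi$, with $\cH$ infinitesimal and $\pi$ a constant finite group. For an elementary abelian $p$-subgroup $E\subseteq\pi$, let $\cH^E$ be its centralizer in $\cH$. We consider points with values in $\bar k$. The description of $V(\cH)$ by one-parameter subgroups identifies $V(\cH^E)$ with $V(\cH)^E$. The K\"unneth formula identifies $V(\cH^E\times E)$ with $V(\cH)^E\times V(E)$. Here $V(E)$ is a vector space, and we let $V(E)^+$ be the complement in $V(E)$ of the subspaces $V(E')$ with $E'\subsetneq E$.

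Let $\tilde X$ be the set of triples $(x,E,v)$ such that
\[ x\in V(\cH)^E \ \ ; \ \ v\in V(E)^+ \ \ ; \ \ (x,v)\ne(0,0),\]
taken modulo the scaling action of $\bar k^\times$ on $(x,v)$. The trivial subgroup $E=1$ is allowed. The Quillen decomposition of Friedlander and Pevtsova \cite[(4.11),(4.12)]{FP05} states:

\medskip
$(\star)$ \ \textit{The inclusions $\cH^E\times E\subseteq\cG$ induce a bijection $\tilde X/\pi\lra X(\cG)(\bar k)$.}

\bigskip
\noindent
\textbf{Proof of Theorems A and B.} Let $k$ be algebraically closed or finite. In the latter case we may pass to a finite extension, so that we can assume $\cG=\cH\rtimes\pi$ as above. Geometric statements refer to $\bar k$.

Let $\cA$ be the poset of elementary abelian $p$-subgroups of $\pi$. We include the trivial subgroup if and only if $\cH$ is not multiplicative. For a chain $\sigma=(E_0\subsetneq\cdots\subsetneq E_n)$ in $\cA$, we put
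\[ X_\sigma:=X(\cH^{E_n}\times E_0) \ \ ; \ \ N_\sigma:=\bigcap_{i=0}^n\Nor_\pi(E_i).\]
We proceed in several steps.

\medskip
(i) \textit{The orbit space $|\cA|/\pi$ of the order complex of $\cA$ is contractible.}

\smallskip
\noindent
If $1\in\cA$, then it is a topological cone. Otherwise $\cH$ is multiplicative, and $p$ divides $|\pi|$ because $\cG$ is not linearly reductive. In that case $|\cA|$ is $\pi$-homotopy equivalent to the complex of all non-trivial $p$-subgroups \cite{TW91}, whose orbit space is contractible by \cite{Sy98}. \hfill $\diamond$

\medskip
(ii) \textit{$X_\sigma$ is point-like, and $X_\sigma/N_\sigma$ is acyclic and simply connected.}

\smallskip
\noindent
If $E_0\ne1$, then $X_\sigma=\PP(V(\cH^{E_n})\times V(E_0))$ is a cone. Every element of $N_\sigma$ has an eigenvector in $V(E_0)$, and hence a fixed point in $X_\sigma$.

If $E_0=1$, then $\cH$ is not multiplicative. By Theorem \ref{Inf} and Lemma \ref{Smith}(1), the group $E_n$ fixes a point $[x]\in X(\cH)$. It acts on the orbit $\bar k^\times\!\cdot x$ via a homomorphism to a quotient of $\bar k^\times$ by a finite subgroup, so that it fixes $x$. Hence $\cH^{E_n}$ is not multiplicative. Theorem \ref{Inf} shows that $X_\sigma$ is point-like, and Corollary \ref{Fix} provides fixed points for the elements of $N_\sigma$ of order prime to $p$.

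In either case, the assertion follows from Lemma \ref{Smith}. \hfill $\diamond$

\medskip
\noindent
Omitting a member of a chain enlarges the group $\cH^{E_n}\times E_0$. Hence the varieties
\[ Z_n:=\Big(\coprod_{\sigma=(E_0\subsetneq\cdots\subsetneq E_n)}X_\sigma\Big)\Big/\pi=\coprod_{[\sigma]}X_\sigma/N_\sigma\]
form a semi-simplicial variety $Z_\bullet$. Inner automorphisms act trivially on cohomology, so that there are compatible finite morphisms $\varepsilon_n:Z_n\lra X(\cG)$.

\medskip
(iii) \textit{The fibre of $Z_\bullet$ over each $\bar k$-point of $X(\cG)$ is a contractible semi-simplicial set.}

\smallskip
\noindent
We view $X_\sigma(\bar k)$ as a subset of $\tilde X$. Given $\eta=[x,E,v]\in\tilde X$, let
\[ \cA_\eta:=\{E'\in\cA \ ; \ E\subseteq E' \ \text{and} \ x\in V(\cH)^{E'}\}.\]
Then $\eta\in X_\sigma$ if and only if $\sigma$ is a chain in $\cA_\eta$. We have $E\in\cA$, for $E=1$ forces $x\ne0$, so that $\cH$ is not multiplicative. Thus $E$ is the least element of $\cA_\eta$. By $(\star)$, the fibre over the image of $\eta$ consists of the chains in $\cA_\eta$ modulo the stabilizer $\pi_\eta$. Its realization $|\cA_\eta|/\pi_\eta$ is a topological cone with apex $E$. \hfill $\diamond$

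\medskip
\noindent
Let $\Lambda$ be $\ZZ/p$ or $\QQ_\ell$. By (iii), the complex
\[ 0\lra\Lambda\lra\varepsilon_{0\ast}\Lambda\lra\varepsilon_{1\ast}\Lambda\lra\cdots\]
of constructible sheaves on $X(\cG)$ is exact. There results a spectral sequence
\[ E_1^{n,j}=\bigoplus_{[\sigma]}\HH^j(X_\sigma/N_\sigma,\Lambda)\Longrightarrow\HH^{n+j}(X(\cG),\Lambda),\]
where $[\sigma]$ runs through the orbits of $n$-chains. Its bottom row is the cochain complex of $|\cA|/\pi$, whose cohomology is $\Lambda$ in degree $0$ by (i).

For $\Lambda=\ZZ/p$, all other rows vanish by (ii). Hence $X(\cG)$ is acyclic, which proves A(3). For $\Lambda=\QQ_\ell$ and finite $k$, the terms with $j>0$ are sums of subspaces $\HH^j(X_\sigma,\QQ_\ell)^{N_\sigma}$. Their Frobenius eigenvalues are divisible by $|k|$ in view of (ii). Together with the trace formula, this proves Theorem B.

Now let $k$ be algebraically closed. The variety $X(\cG)$ is connected, and it is the union of the images of the finitely many rationally chain connected varieties $X_\sigma$. This proves A(1).

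Finally, let $T\lra X(\cG)$ be a finite \'etale cover. For each orbit $[\sigma]$, let $T_\sigma$ be the set of morphisms $X_\sigma/N_\sigma\lra T$ over $X(\cG)$. By (ii), these sets are non-empty, and the face maps induce bijections between them. They thus form a local system on $|\cA|/\pi$, which is constant by (i). A global section of this local system is a morphism $s:Z_0\lra T$ over $X(\cG)$ whose two pull-backs to $Z_1$ agree. The semi-simplicial sets in (iii) are connected, so that $s$ is constant on the fibres of $\varepsilon_0$. Lemma \ref{Glue} provides a section of $T$, and A(2) follows. \hfill $\square$

\bigskip

\begin{Corollary} \label{Pic} Suppose that $k$ is algebraically closed and that $\cG$ is not linearly reductive. There is $a\ge0$ such that $\mathcal L^{\otimes p^a}\cong\cO$ for every numerically trivial line bundle $\mathcal L$ on $X(\cG)$. \end{Corollary}

\begin{proof} The numerically trivial line bundles are the $k$-points of the commutative algebraic group $\Pic^\tau(X(\cG))$. By Theorem A(2) and Kummer theory, this group has no torsion of order prime to $p$. Its reduced identity component is therefore unipotent, and its group of components is a $p$-group. \end{proof}

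\bigskip
\noindent
In particular, the line bundle associated with an endotrivial module is determined by its degrees on curves, up to torsion of bounded $p$-power order.

\bigskip

\section{The congruences of Frobenius and Sylow} \label{S:Syl}
We write $\alpha_p:=\GG_{a(1)}$. Recall that a unipotent infinitesimal group $\cU$ over a perfect field is nilpotent, and that it has $\alpha_p$ both as a subgroup and as a quotient unless it is trivial \cite[Chap.IV]{DG}. Hence every proper subgroup of $\cU$ is properly contained in its normalizer, and lies in the kernel of a non-trivial homomorphism $\cU\lra\alpha_p$.

\bigskip
\noindent
\textbf{Proof of Theorem C.} (1) Every homomorphism $\GG_{a(r)}\lra\cG$ factors through the Frobenius kernel $\cG_r$, which is not multiplicative. Each $\FF_q$-point of $\PP(V_r(\cG_r))$ has exactly $q-1$ rational preimages in $V_r(\cG_r)$. Theorem \ref{Inf} yields
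\[ |V_r(\cG_r)(\FF_q)|=1+(q-1)\,|X(\cG_r)(\FF_q)|\equiv0\pmod q.\]

(2) Let $\cU_0\subseteq\cG$ be the given unipotent subgroup. By a \textit{step} we mean a pair $\cU\lhd\cU'$ of unipotent subgroups containing $\cU_0$ such that $\cU'/\cU\cong\alpha_p$. We count sequences of steps in two ways.

The steps starting at $\cU$ correspond to the subgroups of $\Nor_\cG(\cU)/\cU$ that are isomorphic to $\alpha_p$. These are the $\FF_q$-points of the projectivized nullcone of $\Lie(\Nor_\cG(\cU)/\cU)$. By Theorem \ref{Inf}, their number is either $0$ or congruent to $1$ modulo $q$. By the facts recalled above, it is $0$ exactly when $\cU$ is a maximal unipotent subgroup. Descending induction on the order shows that the number of sequences of steps leading from $\cU_0$ to some maximal unipotent subgroup is congruent to $1$ modulo $q$.

Now let $\cU\supsetneq\cU_0$ be unipotent. The homomorphisms $\cU\lra\alpha_p$ that are trivial on $\cU_0$ form a nonzero, finite dimensional $\FF_q$-vector space. The steps ending at $\cU$ correspond to its lines, so that their number is congruent to $1$ modulo $q$. By ascending induction, the same holds for the number of sequences of steps from $\cU_0$ to any given unipotent $\cU\supseteq\cU_0$. Summing over the maximal $\cU$ and comparing the two counts, we obtain (2).

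Finally, let $(\fg,[p])$ be a restricted Lie algebra that is not a torus. We apply (1) and (2) to the associated group of height one. This gives the statement on maximal unipotent $p$-subalgebras, as well as the case $m=1$. If $x^{[p]^j}\ne0=x^{[p]^{j+1}}$, then $x$ generates an abelian $p$-subalgebra of dimension $j+1$, which has exactly $(q-1)q^j$ generators. For each $j\ge1$, the number of such elements $x$ is therefore divisible by $q$. This settles all $m\ge1$. \hfill $\square$

\bigskip
\noindent
The correspondence used for Theorem \ref{Inf} can also be formed with any module in place of $\fg$:

\bigskip

\begin{Corollary} \label{Sing} Let $\cG$ be infinitesimal and not multiplicative, $M\ne(0)$ be a $\cG$-module. Then
\[ S(M):=\{[m]\in\PP(M) \ ; \ \text{the stabilizer $\cG_m$ is not multiplicative}\}\]
is closed and point-like. If $k=\FF_q$, then the number of vectors of $M$ with multiplicative stabilizer is divisible by $q$. \end{Corollary}

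\begin{proof} Let $I\subseteq\PP(V_r(\cG))\times\PP(M)$ be the closed set of pairs $([\varphi],[m])$ such that the image of $\varphi$ fixes $m$. Its projection to $\PP(M)$ is $S(M)$, and the fibres $\PP(V_r(\cG_m))$ are point-like by Theorem \ref{Inf}. The fibres over $\PP(V_r(\cG))$ are projective spaces, which are non-empty because $\GG_{a(r)}$ is unipotent. Now apply Proposition \ref{Fib} twice. For $k=\FF_q$, the number in question is $|M|-1-(q-1)|S(M)(\FF_q)|\equiv0\pmod q$. \end{proof}

\bigskip

\begin{Remarks} (1) Chains of curves cannot be replaced by single curves in Theorem A(1), because a cone over any projective variety $Y$ occurs. Indeed, let $k$ be algebraically closed. After a Veronese embedding, $Y\subseteq\PP(W)$ is the zero set of finitely many forms of degree $p$. We write them as $w\mapsto\lambda_i(w^{\otimes p})$, with linear forms $\lambda_i$ on $W^{\otimes p}$. Let $\ff=\bigoplus_{j\ge1}\ff_j$ be the free restricted Lie algebra on $W$, so that $w^{[p]}=w^{\otimes p}\in\ff_p\subseteq W^{\otimes p}$. The quotient
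\[ \fu:=\ff\Big/\Big(\big(\ff_p\cap\bigcap_i\ker\lambda_i\big)\oplus\bigoplus_{j>p}\ff_j\Big)\]
is unipotent, and $V(\fu)$ is the product of the affine cone over $Y$ with $\bigoplus_{j\ge2}\fu_j$. If $Y$ is an elliptic curve, then every rational curve in $\PP(V(\fu))$ that does not lie in the vertex $\PP(\bigoplus_{j\ge2}\fu_j)$ lies over a single point of $Y$.

(2) The other parts of Sylow's theorem fail. Let $L_1,L_2$ be two-dimensional spaces over $\FF_q$, and consider
\[ \fg:=L_1\oplus L_2\oplus(L_1\otimes L_2).\]
Here the $L_i$ are elementary abelian, $L_1\otimes L_2$ is a central torus, and $[a,b]=a\otimes b$ for $a\in L_1$ and $b\in L_2$. The unipotent $p$-subalgebras correspond bijectively to the subspaces of $L_1\oplus L_2$ on which the bracket vanishes. The maximal such subspaces are $L_1$, $L_2$ and the lines contained in neither. Hence maximal unipotent subalgebras of different dimensions occur, and the number of those of largest dimension is $2$. The total number is
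\[ 2+(q^2-1)(q+1)=q^3+q^2-q+1.\]
Thus Theorem C(2) requires counting all maximal unipotent subgroups, and its modulus cannot be replaced by $q^2$. \end{Remarks}

\bigskip

\end{document}
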